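\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bw}{\mathbf w}
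\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dB}{\dim_{\mathrm B}}
\newcommand{\dL}{\dim_{\mathrm{LY}}}
\newcommand{\uAv}{\overline{\mathrm{Av}}_t\,}
\newcommand{\lAv}{\underline{\mathrm{Av}}_t\,}
\DeclareMathOperator{\dist}{dist}

\title{Dimensions of repellers and of attractors of non-linear IFSs\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on a manifold of any dimension, and for every $1<r\le\infty$, the Hausdorff and box dimensions of a repeller equal the zero of the sub-additive topological pressure for a $C^r$-open and dense set of maps. For $r=1$ this holds on a residual set. Li, Pan, Tong and Xu had obtained the formula on a residual set, for surfaces and $r>1$. Our result follows from an explicit criterion on periodic points, which assumes neither domination nor bunching. As applications, we show that the dimension of a transitive $C^{1+\alpha}$ surface repeller can drop only if the derivative preserves a continuous field of lines or of pairs of lines, and we prove the formula for an open and dense set of strongly separated non-linear iterated function systems in $\R^d$.
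\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

By the work of Bowen \cite{Bow79} and Ruelle \cite{Rue}, the dimension of a conformal repeller is the zero of a pressure function. For a non-conformal repeller $\Lambda$, the candidate is the zero $s_0$ of Falconer's sub-additive pressure $P_{\mathrm{sub}}$ (Section~\ref{sec:pressure}). After results of Falconer \cite{Fal} and Zhang \cite{Zha}, Feng and Simon \cite{FS1} proved that every $C^1$ repeller satisfies
\begin{equation}\label{eq:upper}
\dH\Lambda\le\overline{\dim}_{\mathrm B}\Lambda\le s_0 .
\end{equation}
Carpets \cite{McM} show that $\dH\Lambda<s_0$ is possible. The problem is to show that this is exceptional.

Cao, Pesin and Zhao \cite{CPZ} gave a general lower bound, which is usually smaller than $s_0$. Feng and Simon \cite{FS2} proved equality for almost every member of certain families, such as triangular ones. Recently Li, Pan, Tong and Xu \cite{LPTX} solved the problem on surfaces: for $r>1$, equality holds on a $C^r$-residual set, and also for every $su$-non-integrable surface repeller with a dominated splitting. For \emph{affine} iterated function systems, equality is known under separation and irreducibility hypotheses. This is due to B\'ar\'any, Hochman and Rapaport \cite{BHR} in the plane, to Rapaport \cite{Rap} and Morris and Sert \cite{MSe} in $\R^3$, and to Li, Pan and Zhang \cite{LPZ} in $\R^d$. We know of no general result of this kind for non-linear repellers in dimension three or more.

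In this paper we prove the formula in every dimension, and on an open and dense set. Let $M$ be a Riemannian manifold of dimension $d\ge2$ and let $f\colon M\to M$ be $C^1$. A nonempty compact set $\Lambda=\Lambda_f$ is a \emph{repeller} if
\begin{enumerate}[(i)]
\item $\Lambda=\{x: f^n(x)\in U\text{ for all }n\ge0\}$ for some open set $U$;
\item $\|D_xf\,v\|\ge\kappa\|v\|$ for some $\kappa>1$ and all $x\in\Lambda$, $v\in T_xM$;
\item $f|_\Lambda$ has no wandering points.
\end{enumerate}
We give $C^r(M,M)$ the topology of $C^r$ convergence on compact sets. Each $g$ near $f$ has a repeller $\Lambda_g$ conjugate to $\Lambda_f$, its \emph{continuation}. We write $s_0(g)$ for the zero of its pressure.

\begin{thmx}\label{thm:A}
Let $r\in[1,\infty]$ and let $(\Lambda_f,f)$ be a $C^r$ repeller in a manifold of any dimension. There are an open neighborhood $U_f\subseteq C^r(M,M)$ of $f$ and a set $\cV\subseteq U_f$ such that
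\[
\dH\Lambda_g=\dB\Lambda_g=s_0(g)\qquad\text{for every }g\in\cV ,
\]
where $\cV$ is open and dense in $U_f$ if $r>1$, and residual in $U_f$ if $r=1$.
\end{thmx}

The openness and the case $r=1$ go beyond \cite[Theorem~A]{LPTX} also on surfaces. We do not know whether $\cV$ can be taken open when $r=1$.

Theorem~\ref{thm:A} comes from a criterion for a single map. Local inverses of iterates of $f$ that send $x\in\Lambda$ into $\Lambda$ are called \emph{branches at $x$}. They are defined on a ball $B(x,r_0)$ of uniform radius. For a periodic point $q\in\Lambda$ of period $n_q$, let $\varphi_q$ be the branch of $f^{-n_q}$ that fixes $q$. List the eigenvalues of $D\varphi_q(q)$ by decreasing modulus, and call $j\in\{1,\dots,d-1\}$ a \emph{gap} of $q$ if the $j$-th and $(j+1)$-th moduli differ. A gap splits $T_qM$ into a weak unstable space $W_j(q)$, belonging to the first $j$ eigenvalues, and a strong unstable space $V^j(q)$. If $f$ is $C^{1+\alpha}$, the latter extends to $B(q,r_0)$ by the formula, read in a chart,
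\[
V^j_q(z)=\lim_{n\to\infty}\bigl(D\varphi_q^n(z)\bigr)^{-1}V^j(q).
\]
A \emph{loop} at a periodic point $p$ is a branch $v$ at $p$ with $v(p)\in B(p,r_0)$. We say that $p$ is
\begin{itemize}
\item \emph{pinching} if every $j\in\{1,\dots,d-1\}$ is a gap of $p$;
\item \emph{twisting} if, moreover, there is a loop $v$ at $p$ such that, for every $j$, the space $Dv(p)^{-1}V^j_p(v(p))$ is transverse to every sum of $j$ eigenlines of $D\varphi_p(p)$;
\item \emph{linked} to a periodic point $q$ if $p$ is pinching and there is a branch $u$ at $p$, with $u(p)\in B(q,r_0)$, such that $Du(p)W_j(p)$ is transverse to $V^j_q(u(p))$ for every gap $j$ of $q$.
\end{itemize}
The first two conditions are modeled on those of Bonatti and Viana \cite{BV}, but need no fiber bunching. The third excludes an invariant bundle that is weak at $p$ and strong at $q$.

\begin{thmx}\label{thm:B}
Let $(\Lambda_f,f)$ be a transitive $C^{1+\alpha}$ repeller. Suppose that some periodic point is pinching, twisting, and linked to every periodic point. Then
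\[
\dH\Lambda_f=\dB\Lambda_f=\sup\{\dH\mu:\mu\text{ ergodic on }\Lambda_f\}=s_0 .
\]
Moreover, $g\mapsto\dH\Lambda_g$ is continuous at $f$ in the $C^1$ topology.
\end{thmx}

The lower bound in Theorem~\ref{thm:B} is obtained from measures on \emph{horseshoe repellers}, that is, repellers conjugate to a full shift on at least two symbols. A repeller is \emph{totally dominated} if, over its space of pre-histories $\hat x$, there is a continuous invariant splitting into lines $E_1(\hat x)\oplus\dots\oplus E_d(\hat x)$ such that some iterate of $f$ expands each $E_{j+1}$ at least twice as much as $E_j$. The space $W_j(x)=E_1(\hat x)\oplus\dots\oplus E_j(\hat x)$ depends only on the base point $x$. We call such a repeller \emph{$su$-non-integrable} if, for each $1\le j<d$, some point $x$ has pre-histories $\hat x,\hat x'$ with
\begin{equation}\label{eq:nonint}
W_{j-1}(x)\oplus E_{j+1}(\hat x)\neq W_{j-1}(x)\oplus E_{j+1}(\hat x').
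\end{equation}
For horseshoes in surfaces this is the condition of \cite{LPTX}. An invariant measure of full support on a horseshoe is \emph{quasi-Bernoulli} if $\mu[ww']/(\mu[w]\mu[w'])$ is bounded away from $0$ and $\infty$ over all words $w,w'$. Examples are Bernoulli measures with positive weights and equilibrium states of H\"older potentials.

\begin{thmx}\label{thm:C}
Let $(\Lambda_f,f)$ be a totally dominated, $su$-non-integrable $C^{1+\alpha}$ horseshoe repeller. Every quasi-Bernoulli measure $\mu$ on $\Lambda_f$ is exact dimensional, and $\dH\mu$ equals the Lyapunov dimension $\dL\mu$. Consequently, $\Lambda_f$ carries a unique ergodic measure of dimension $\dH\Lambda_f=s_0$.
\end{thmx}

The case of Bernoulli measures on surfaces is \cite[Theorem~C]{LPTX}.

\subsection{Applications}

On surfaces we can remove the domination hypothesis from \cite[Theorem~B]{LPTX}. The result is a non-linear counterpart of the strong irreducibility criterion of \cite{BHR}.

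\begin{thmx}\label{thm:D}
Let $(\Lambda_f,f)$ be a transitive $C^{1+\alpha}$ surface repeller with $\dH\Lambda_f<s_0$. Then $Df$ preserves a continuous field of lines, or of pairs of lines, over $\Lambda_f$. If there is a dominated splitting, then its strong direction depends only on the base point.
\end{thmx}

A $C^r$ \emph{iterated function system} (IFS) on a bounded open set $U\subset\R^d$ is a tuple $\Phi=(\phi_1,\dots,\phi_m)$ of uniformly contracting $C^r$ embeddings with $\overline{\phi_i(U)}\subset U$. It satisfies the \emph{strong separation condition} (SSC) if the images $\phi_i(\Lambda_\Phi)$ of its attractor are disjoint. The attractor is then a repeller for the inverse maps, and we write $s_0(\Phi)$ for the zero of its pressure.

\begin{thmx}\label{thm:E}
Let $r\in[1,\infty]$ and let $\Phi$ be a $C^r$ IFS in $\R^d$ with the SSC. In a neighborhood of $\Phi$ in $C^r(U,\R^d)^m$, the equalities $\dH\Lambda_\Psi=\dB\Lambda_\Psi=s_0(\Psi)$ hold on an open and dense set if $r>1$, and on a residual set if $r=1$.
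\end{thmx}

\subsection{Strategy of the proofs}

\subsubsection*{Partial dimensions}
As in the theory of Ledrappier and Young \cite{LY}, the measure in Theorem~\ref{thm:C} has partial dimensions $\gamma_1,\dots,\gamma_d\in[0,1]$, one for each line $E_j$. The theorem reduces to the implications
\[
\gamma_{j+1}>0\quad\Longrightarrow\quad\gamma_j=1 .
\]
The idea of proving such a statement by comparing two nearby projections, and applying Hochman's inverse theorem \cite{Hoc}, is due to Wu \cite{Wu}. It was brought to non-linear maps in \cite{LPTX}. Li, Pan and Zhang \cite{LPZ} used it in higher dimensions for affine maps, with pairs of nearby pasts and a reduction modulo the weak directions. Condition \eqref{eq:nonint} corresponds to the case of consecutive indices in their Oseledets non-concentration property.

\subsubsection*{Boxes}
Our implementation rests on an entropy formula for small boxes with sides parallel to $E_1,\dots,E_d$. On average over scales, dividing the $j$-th side by $2^m$ produces entropy $\gamma_jm+o(m)$, whatever the shape of the box, within a range of shapes of size $O(m)$. We fix the shape before letting the size tend to zero. The geometry is then linear, and no regularity of holonomies is needed.

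Now take two pasts with a long common final word. For a suitable shape, the change of box coordinates between them is almost diagonal, except for an entry of order one in position $(j,j+1)$. The new $j$-th coordinate is thus the sum of the old $j$-th and $(j+1)$-th coordinates. These two are almost independent, yet their sum has no more entropy than the first. The inverse theorem then gives the implication.

\subsubsection*{From measures to sets}
The horseshoes of Katok \cite{KH} and of Cao, Pesin and Zhao \cite{CPZ} are dominated only at the gaps of the Lyapunov spectrum. We make their orbits spend a small proportion of time near the point $p$ of Theorem~\ref{thm:B}. This opens all the other gaps. Linking ensures that the exponents change little, and twisting gives \eqref{eq:nonint}. The construction is a non-linear relative of those in \cite{AMS,MSh,MSe}.

\subsubsection*{Openness}
Being linked to every periodic point is a countable intersection of open conditions, so its robustness needs an argument. We show that a failure of linking singles out an index $j$ with two properties. A small perturbation creates a periodic point, to which $p$ is linked, that rotates in the directions $j$ and $j+1$. But if such a point already exists, the failure cannot occur. The creation of non-real eigenvalues from non-transversality is familiar from \cite{BDP,ABY}.

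\subsection{Structure of the paper}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:boxes} proves the entropy formula for boxes, and Section~\ref{sec:sum} the sum set estimate. Theorem~\ref{thm:C} is proved in Section~\ref{sec:growth}, Theorems~\ref{thm:B} and~\ref{thm:A} in Section~\ref{sec:approx}, and Theorems~\ref{thm:D} and~\ref{thm:E} in Section~\ref{sec:appl}. Appendix~\ref{app} shows that the hypotheses of Theorem~\ref{thm:B} hold on an open and dense set.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$. The symbols $\lesssim$ and $\asymp$ hide multiplicative constants, and $\theta$ denotes a constant in $(0,1)$. The partition of Euclidean space into dyadic cubes of side $2^{-t}$ is $\cD_t$. The singular values of a matrix are $\sigma_1\ge\dots\ge\sigma_d$. A \emph{flag} $F$ is a chain $0=F_0\subset F_1\subset\dots\subset F_d$ with $\dim F_j=j$.

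\subsection{Repellers and branches}
We use the following standard facts; see \cite{PU} and \cite[Section~2]{LPTX}. After decreasing $\kappa>1$, there is $r_0>0$ such that whenever $y\in\Lambda$ and $f^n(y)=x$, the local inverse of $f^n$ sending $x$ to $y$ is defined on $B(x,r_0)$, is $\kappa^{-n}$-Lipschitz, and maps $\Lambda\cap B(x,r_0)$ into $\Lambda$. We call $n$ the \emph{length} of this branch. Distinct branches of equal length on the same ball have disjoint images. The constants are uniform on a $C^1$ neighborhood of $f$, and the conjugacy $\iota_g\colon\Lambda_f\to\Lambda_g$ depends continuously on $g$. Derivatives at nearby points are compared in exponential charts.

A repeller is a finite disjoint union of transitive repellers. In a transitive repeller the periodic points are dense, and so are the iterated preimages of any point.

\subsection{Sub-additive pressure and Lyapunov dimension}\label{sec:pressure}
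Let $\mu$ be ergodic, with entropy $h_\mu$ and Lyapunov exponents $0<\chi_1\le\dots\le\chi_d$. Let $S_\mu\colon[0,d]\to\R$ be the piecewise linear interpolation of $S_\mu(j)=\chi_1+\dots+\chi_j$. The \emph{Lyapunov dimension} $\dL\mu$ is the solution of $S_\mu(s)=h_\mu$. By the variational principle of \cite{CFH},
\[
P_{\mathrm{sub}}(s)=\sup_{\mu\text{ ergodic}}\bigl(h_\mu-S_\mu(s)\bigr),
\qquad\text{so that}\qquad s_0=\sup_{\mu\text{ ergodic}}\dL\mu .
\]
Besides \eqref{eq:upper}, which is \cite[Theorem~1.3]{FS1}, we use \cite[Theorem~1.4]{FS1}: the upper pointwise dimension of an ergodic measure $\mu$ on a $C^1$ repeller is at most $\dL\mu$ almost everywhere.

The function $g\mapsto s_0(g)$ is upper semicontinuous in the $C^1$ topology. To see this, identify the invariant measures of $g$ and $f$ through $\iota_g$. Entropy is upper semicontinuous in $\mu$. By sub-additivity, $-S_\mu(s)$, extended to all invariant measures, is an infimum of continuous functions of $(g,\mu)$. Since the invariant measures form a compact set, $P_{\mathrm{sub}}(s)<0$ is an open condition on $g$.

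\subsection{Cones and total domination}
For $v\in\R^d$ let $v_{\le j}$ and $v_{>j}$ consist of its first $j$ and last $d-j$ coordinates. For $0\le j\le d$ put
\[
\cC_j=\{v:|v_{>j}|\le|v_{\le j}|\},\qquad \cC^j=\{v:|v_{\le j}|\le|v_{>j}|\}.
\]
An invertible matrix satisfies the \emph{cone condition} if it maps $\cC_j\setminus\{0\}$ into the interior of $\cC_j$ for $1\le j<d$. Its inverse then preserves each $\cC^j$.

Let $\cA$ be a compact set of such matrices. A product $A=A_n\cdots A_1$ of elements of $\cA$ acts on the $j$-planes contained in $\cC_j$ with Lipschitz constant $O(\theta^n)$. It multiplies the volume on each of them by $\asymp\sigma_1(A)\cdots\sigma_j(A)$. For such products we have the usual consequences of domination (see \cite{BG,BPS}):
\begin{enumerate}[(L1)]
\item $\sigma_j(AA')\asymp\sigma_j(A)\sigma_j(A')$ and $\sigma_{j+1}(A)\lesssim\theta^n\sigma_j(A)$;
\item $|Av|\gtrsim\sigma_j(A)|v|$ if $v\in\cC_j$, and $|Av|\lesssim\sigma_{j+1}(A)|v|$ if $Av\in\cC^j$;
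\item $|\log\sigma_j(A_n\cdots A_1)-\log\sigma_j(A'_n\cdots A'_1)|\lesssim1+\sum_i\|A_i-A'_i\|$.
\end{enumerate}
For (L3), replace one factor at a time, and use the contraction on $j$-planes to compare volumes.

If the branches of a horseshoe satisfy the cone condition in some coordinates, then it is totally dominated, with $W_j\subset\cC_j$ and $E_{j+1}\oplus\dots\oplus E_d\subset\cC^j$. The converse also holds.

\begin{lem}\label{lem:normal}
A totally dominated horseshoe repeller has a neighborhood that embeds smoothly in $\R^d$ so that $(D_xf)^{-1}$ satisfies the cone condition for every $x\in\Lambda$.
\end{lem}

\begin{proof}
As $\Lambda$ is a Cantor set, it has a continuous frame adapted to the flag $(W_j)$. In this frame $(Df)^{-1}$ is upper triangular, with diagonal entries $b_1,\dots,b_d$. The function $\log|b_j|$ is cohomologous to its Birkhoff average of any fixed length. By domination we can therefore rescale the frame so that $|b_1|>\dots>|b_d|$ everywhere. Multiplying the $i$-th vector by $\eta^i$, with $\eta$ small, makes the other entries small, and the cone condition follows. On disjoint neighborhoods of the cylinders of a large length, choose charts that nearly send this frame to the standard one, and translate their images apart.
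\end{proof}

\subsection{Periodic points}
Let $f$ be $C^{1+\alpha}$, let $q$ be periodic, and put $D=D\varphi_q(q)$.

\begin{lem}\label{lem:asymp}
Let $\rho$ be the spectral radius of $\wedge^jD$. Suppose that $\rho^{-1}\wedge^jD=R\oplus R'$, where $R$ is an isometry of a subspace $\Pi$ for some norm and $R'$ has spectral radius $\rho'<1$. Let $\max\{\rho',\kappa^{-\alpha n_q}\}<\theta<1$. There are surjective linear maps $L(z)\colon\wedge^j\R^d\to\Pi$, continuous in $z\in B(q,r_0)$, such that $L(q)$ is the spectral projection and
\[
\rho^{-n}\wedge^jD\varphi_q^n(z)=R^nL(z)+O(\theta^n).
\]
\end{lem}

\begin{proof}
Put $B=R\oplus R'$. The left side is $P_n=(B+B_n)\cdots(B+B_1)$, where $\|B_k\|\lesssim\kappa^{-\alpha n_qk}$. Since $\|B\|=1$ in a suitable norm, the $P_n$ are bounded. The identity $P_n=B^n+\sum_{k\le n}B^{n-k}B_kP_{k-1}$ gives the estimate with $L(z)=\pi+\sum_{k\ge1}R^{-k}\pi B_kP_{k-1}$, where $\pi$ is the spectral projection onto $\Pi$. This map is surjective near $q$. It is surjective everywhere because $RL(z)=\rho^{-1}L(\varphi_qz)\wedge^jD\varphi_q(z)$.
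\end{proof}

Suppose that $j$ is a gap of $q$, or that $j=d$. Let $\lambda_j$ be the dominant eigenvalue of $\wedge^jD$, and let $\bw_j$ be a unit vector spanning $\wedge^jW_j(q)$, where $W_d(q)=T_qM$. The lemma gives a nonzero $j$-form $\Theta^j_q(z)$ with
\begin{equation}\label{eq:asymp}
\lambda_j^{-n}\wedge^jD\varphi_q^n(z)\,\bw=\Theta^j_q(z)(\bw)\,\bw_j+O(\theta^n|\bw|).
\end{equation}
This form is a limit of normalized pull-backs of the decomposable form $\Theta_q^j(q)$. So it is decomposable, the limit defining $V^j_q(z)$ exists, and $V^j_q(z)$ is its kernel. In particular, a $j$-plane transverse to $V_q^j(z)$ converges to $W_j(q)$ under $D\varphi_q^n(z)$. The estimate is uniform over maps that are $C^1$-close to $f$ and bounded in $C^{1+\alpha}$. Among such maps, $\Theta^j_q$ therefore varies continuously.

\begin{lem}\label{lem:steer}
Let $p$ be a pinching and twisting point of a transitive repeller. For every $x\in\Lambda$ and every flag $F$ in $T_xM$, there are branches $u$ at $x$ with $(u(x),Du(x)F)$ arbitrarily close to $(p,W(p))$.
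\end{lem}

\begin{proof}
Since the preimages of $x$ are dense, we may assume that $x\in B(p,r_0)$. The orbit of $(x,F)$ under $\varphi_p$ accumulates on a nonempty compact $D\varphi_p(p)$-invariant set of flags at $p$. Every subspace of $T_pM$ converges under $D\varphi_p(p)^n$ to a sum of eigenlines, as one sees from a basis in echelon form. So the orbit accumulates on a flag made of sums of eigenlines. At a point of the orbit near this flag, apply the twisting loop. The image is transverse to every $V^j_p$, and further iteration of $\varphi_p$ takes it to $(p,W(p))$.
\end{proof}

\section{Partial dimensions and entropy of boxes}\label{sec:boxes}

In this section $(\Lambda,f)$ is a totally dominated $C^{1+\alpha}$ horseshoe repeller, embedded in $\R^d$ as in Lemma~\ref{lem:normal}, and $\mu$ is a quasi-Bernoulli measure of entropy $h$. Non-integrability is not needed yet.

We identify $x\in\Lambda$ with its itinerary $x_1x_2\dots$ and write $x|n$ for the first $n$ letters. A word $w$ gives a branch $\varphi_w(x)=wx$ and a cylinder $[w]=\varphi_w(\Lambda)$. A \emph{past} $\omega\in\Sigma^-$ is a left-infinite word, and $\omega|n$ denotes its last $n$ letters. The space of pre-histories is $\Sigma^-\times\Lambda$, with the map $\hat f(\omega,x)=(\omega x_1,fx)$. Let $\hat\mu$ be the natural extension of $\mu$ and $\mu_-$ its marginal on $\Sigma^-$. The quasi-Bernoulli property implies that $\hat\mu$ is ergodic and that $\hat\mu\asymp\mu_-\times\mu$.

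\subsection{Strong unstable leaves}
Fix a compact set $\cA$ of matrices satisfying the cone condition, whose interior contains $(D_xf)^{-1}$ for all $x\in\Lambda$. Fix $x_*\in\Lambda$ and put $\sigma_j(w)=\sigma_j(D\varphi_w(x_*))$. By (L1)--(L3) and the H\"older continuity of $Df$,
\begin{equation}\label{eq:distortion}
\sigma_j(ww')\asymp\sigma_j(w)\sigma_j(w'),\qquad
\bigl\|D\varphi_w(x)|_{E_j(\omega w,x)}\bigr\|\asymp\sigma_j(w).
\end{equation}
Hence $-\frac1n\log\sigma_j(x|n)\to\chi_j$ almost everywhere and in $L^1$, and $\chi_1<\dots<\chi_d$.

Put $\Delta_n=\Delta_n(\omega,x,y)=\varphi_{\omega|n}(x)-\varphi_{\omega|n}(y)$. Then $|\Delta_n|\lesssim\theta^n$. So there is $n_0$ such that $\Delta_{n+1}=A_n\Delta_n$ for $n\ge n_0$, where $A_n\in\cA$ is the average of the derivative of a one-step branch over a short segment. By (L2) and (L3), for $n\ge n_*\ge n_0$,
\begin{align}
\dist(\Delta_{n_*},\cC^j)&\le C(n_*)\,|\Delta_n|/\sigma_j(\omega|n) &&(1\le j\le d),\label{eq:secant1}\\
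\Delta_n\in\cC^j\ &\Longrightarrow\ |\Delta_n|\lesssim\sigma_{j+1}(\omega|n) &&(0\le j<d).\label{eq:secant2}
\end{align}

Say that $(\omega,x)$ and $(\omega,y)$ lie on the same \emph{$j$-leaf} if $\Delta_n\in\cC^j$ for all $n\ge n_0$. This is a closed condition. For $j\ge1$ it is equivalent to $|\Delta_n|=o(\sigma_j(\omega|n))$, by \eqref{eq:secant1} and \eqref{eq:secant2}, so it is an equivalence relation. Let $\xi_j$ be the partition of $\Sigma^-\times\Lambda$ into $j$-leaves. Then $\xi_{j+1}$ refines $\xi_j$, the partition $\xi_0$ records only the past, and $\xi_d$ is the partition into points. If $\cX$ is the partition according to $x_1$, then
\begin{equation}\label{eq:increasing}
\hat f^{-1}\xi_j=\xi_j\vee\cX .
\end{equation}

\begin{lem}\label{lem:straight}
Let $x,y\in[w]$, where $w$ has length $n$, and suppose that $\hat f^n(\omega,x)$ and $\hat f^n(\omega,y)$ lie on the same $(j-1)$-leaf. Then $|x-y|\lesssim\sigma_j(w)$ and, uniformly as $n\to\infty$,
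\[
\dist\bigl(x-y,E_j(\omega,x)\bigr)=o(\sigma_j(w)).
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:secant2} to the past $\omega w$ at the times $n+k$ and $n-k$. For $0\le k\le n$ we get
\[
|\varphi_{\omega|k}(x)-\varphi_{\omega|k}(y)|\lesssim\sigma_j(\omega|k)\sigma_j(w),\qquad
|f^kx-f^ky|\lesssim\sigma_j(w)/\sigma_j(x|k).
\]
The case $k=0$ is the first claim. Let $(\omega,x,u)$ now be a limit of triples $(\omega,x,(x-y)/\sigma_j(w))$ with $n\to\infty$. Then $|D\varphi_{\omega|k}(x)u|\lesssim\sigma_j(\omega|k)$ and $|D_xf^ku|\lesssim1/\sigma_j(x|k)$ for all $k$. By \eqref{eq:distortion} and (L1), the first bound excludes components of $u$ in $E_i$ for $i<j$, and the second for $i>j$. So $u\in E_j(\omega,x)$, and compactness gives the second claim.
\end{proof}

\subsection{Partial dimensions}
Following \cite{LY}, let $I_j$ be the conditional information function of $\cX$ given $\xi_j$, and put
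\[
h_j=H_{\hat\mu}(\cX\mid\xi_j)=\int I_j\,d\hat\mu,\qquad
\gamma_j=\frac{h_{j-1}-h_j}{\chi_j},\qquad\gamma=\gamma_1+\dots+\gamma_d .
\]
Since $h=h_0\ge h_1\ge\dots\ge h_d=0$, we have
\begin{equation}\label{eq:LY}
\gamma_j\ge0,\qquad\sum_j\gamma_j\chi_j=h .
\end{equation}
By \eqref{eq:increasing}, the conditional information of $x|N$ given $\xi_j$ is $\sum_{k<N}I_j\circ\hat f^k$.

The next lemma counts cylinders that lie close to a common leaf.

\begin{lem}\label{lem:count}
For every $\eps>0$ there are $n_*\ge n_0$, $\delta>0$, and continuous functions $\psi_1,\dots,\psi_d$ on $\Sigma^-\times\Lambda$ with $\int\psi_j\,d\hat\mu\le h_j+\eps$, such that the following holds. Let $\omega\in\Sigma^-$, $n<n'$, and let $Y$ be contained in a cylinder of length $n$. Suppose that
\begin{equation}\label{eq:close}
\dist\bigl(\Delta_{n_*}(\omega w,f^kx,f^ky),\cC^j\bigr)\le\delta
\end{equation}
whenever $x,y\in Y\cap[w]$ and $w$ has length $k\in[n,n')$. Suppose also that $\sum_{k=n}^{n'-1}\psi_j(\hat f^k(\omega,x))\le b$ for all $x\in Y$. Then $Y$ meets at most $2^{b+\eps(n'-n)}$ cylinders of length $n'$.
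\end{lem}

\begin{proof}
The space of $j$-leaves is compact and metrizable, because the relation is closed. The conditional law of $x_1$ given $\xi_j$ is a measurable function on this space. Mix it with a small multiple of the uniform law, and approximate the result in $L^1$ by a continuous function with the same lower bound. We obtain positive probability vectors $Q(\,\cdot\mid\omega,x)$ on the alphabet, continuous in $(\omega,x)$ and constant on $j$-leaves, such that $\psi_j(\omega,x)=-\log Q(x_1\mid\omega,x)$ has integral at most $h_j+\eps$.

Let $O$ be the open set of triples $(\omega,x,y)$ with $Q(\,\cdot\mid\omega,y)>2^{-\eps}Q(\,\cdot\mid\omega,x)$. The compact sets $\{\Delta_n\in\cC^j\}$ decrease to the leaf relation, which lies in $O$. Hence $\{\dist(\Delta_{n_*},\cC^j)\le\delta\}\subset O$ for every large $n_*$ and some $\delta>0$.

For each word $w$ of length $k\in[n,n')$ whose cylinder meets $Y$, choose $y_w\in Y\cap[w]$. Use $Q(\,\cdot\mid\omega w,f^ky_w)$ as the law of the letter that follows $w$. By \eqref{eq:close}, this random procedure reaches every cylinder of length $n'$ that meets $Y$ with probability at least $2^{-b-\eps(n'-n)}$.
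\end{proof}

\begin{prop}\label{prop:dim}
\begin{enumerate}[(1)]
\item $H_\mu(\cD_t)\le\gamma t+o(t)$.
\item For every $\eps>0$ and every $g$ sufficiently $C^1$-close to $f$, each Borel set of positive $(\iota_g)_*\mu$-measure has Hausdorff dimension at least $\gamma-\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $n_j=\lfloor t/\chi_j\rfloor$ for $1\le j\le d$, and $n_{d+1}=0$. Summation by parts gives
\begin{equation}\label{eq:abel}
\sum_{j=1}^d(n_j-n_{j+1})(h-h_j)=\sum_{j=1}^dn_j(h_{j-1}-h_j)=\gamma t+O(1).
\end{equation}
By \eqref{eq:secant2}, for $j<d$ the atom of $\hat f^{-n}\xi_j$ at $(\omega,x)$ has diameter $\lesssim\sigma_{j+1}(x|n)$. Therefore
\[
H(\cD_t\mid\hat f^{-n_{j+1}}\xi_j)\le d\int\log^+\bigl(2^t\sigma_{j+1}(x|n_{j+1})\bigr)\,d\mu+O(1)=o(t).
\]
For $j=d$ the left side is zero. Let $\cB_j=\hat f^{-n_j}\xi_0$, and let $\cX_j$ record the letters $x_k$ with $n_{j+1}<k\le n_j$. Then $\cB_j=\cB_{j+1}\vee\cX_j$, so
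\begin{align*}
H(\cD_t\mid\cB_{j+1})-H(\cD_t\mid\cB_j)&=H(\cX_j\mid\cB_{j+1})-H(\cX_j\mid\cB_{j+1}\vee\cD_t)\\
&\le H(\cX_j\mid\cB_{j+1})-H(\cX_j\mid\hat f^{-n_{j+1}}\xi_j)+H(\cD_t\mid\hat f^{-n_{j+1}}\xi_j)\\
&=(n_j-n_{j+1})(h-h_j)+o(t).
\end{align*}
Sum over $j$ and use $H(\cD_t\mid\cB_1)=o(t)$. This gives $H(\cD_t\mid\xi_0)\le\gamma t+o(t)$. Since $\hat\mu\asymp\mu_-\times\mu$, conditioning on $\xi_0$ changes the entropy by $O(1)$.

(2) Take $n_*,\delta,\psi_j$ from Lemma~\ref{lem:count}. Let $\Delta_n^g$ be defined like $\Delta_n$, with each point of $\Lambda$ replaced by its image under $\iota_g$. If $g$ is close to $f$, then $|\Delta^g_{n_*}-\Delta_{n_*}|\le\delta/2$, and the averaged derivatives for $g$ lie in $\cA$ and are uniformly close to those for $f$. By (L2) and (L3) we may thus assume that
\begin{equation}\label{eq:secantg}
\dist(\Delta_{n_*},\cC^j)\le\delta/2+C\,2^{\eps k}|\Delta^g_k|/\sigma_j(\omega|k)\qquad(k\ge n_*).
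\end{equation}

Fix a typical past $\omega$. By Egorov's theorem there is $G\subset\Lambda$, of measure as close to $1$ as we like, on which the following converge uniformly: the Birkhoff averages of $\psi_j$ at $(\omega,x)$, the quantities $-\frac1n\log\sigma_j(x|n)$, and $-\frac1n\log\mu[x|n]$. Let $Y$ be the set of $x\in G$ such that $\iota_g(x)$ lies in a given ball of radius $2^{-t}$. This time put $n_j=\lfloor t/(\chi_j+3\eps)\rfloor$ and $n_{d+1}=n_*$.

Let $x,y\in Y\cap[w]$, where $w$ has length $k\in[n_{j+1},n_j)$. Then $|\Delta_k^g(\omega w,f^kx,f^ky)|\le2^{1-t}$ and $\sigma_j(w)\gtrsim2^{-k(\chi_j+\eps)}$. So \eqref{eq:secantg} gives \eqref{eq:close} for large $t$. Apply Lemma~\ref{lem:count} successively for $j=d,\dots,1$. The logarithm of the number of cylinders of length $n_1$ that meet $Y$ is at most $\sum_j(n_j-n_{j+1})(h_j+2\eps)+o(t)$. Each of them has measure $2^{-n_1h+o(t)}$. As in \eqref{eq:abel}, we obtain $\mu(Y)\le2^{-t(\gamma-O(\eps))}$ for large $t$, with a constant independent of $G$. The mass distribution principle finishes the proof.
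\end{proof}

\subsection{Boxes}
Choose a point $x_Q\in Q\cap\Lambda$ in each dyadic cube $Q$ that meets $\Lambda$. A \emph{$K$-frame} for a past $\omega$ assigns to each such $Q$ linear forms $\ell_{Q,1},\dots,\ell_{Q,d}$, with norms in $[K^{-1},K]$, such that $\ell_{Q,i}$ vanishes on $E_k(\omega,x_Q)$ for $k\ne i$. For a \emph{shape} $a\in\Z_{\ge0}^d$, let $\cP_t(a)$ be the partition of $\Lambda$ that records the cube $Q\in\cD_t$ containing $x$ and the integers
\[
\lfloor2^{t+a_i}\ell_{Q,i}(x)\rfloor,\qquad1\le i\le d.
\]
We write $\one_j$ for the $j$-th basis vector of $\Z^d$. The upper and lower limits of averages over $1\le t\le T$, as $T\to\infty$, are denoted by $\uAv$ and $\lAv$.

\begin{prop}\label{prop:box}
There is a set $\Omega\subset\Sigma^-$ of full measure with the following property. For all $\eps>0$ and $K\ge1$ there is $m_0$ such that
\[
\uAv\mu\Bigl\{x:\ \mu\bigl(\cP_t(a+m\one_j)(x)\bigr)>2^{-(\gamma_j-\eps)m}\mu\bigl(\cP_t(a)(x)\bigr)\Bigr\}\le\eps
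\]
for all $m\ge m_0$, all $\omega\in\Omega$, all $K$-frames for $\omega$, all shapes $a$, and all $j$.
\end{prop}

\begin{proof}
The implicit constants in this proof do not depend on $\omega$, $a$ or $m$. Take a rational $\eta>0$ much smaller than $\eps$, apply Lemma~\ref{lem:count} to $\eta$, and put $N=\lfloor m/(\chi_j+2\eta)\rfloor$. Let $G\subset\Sigma^-\times\Lambda$ be the set where
\[
\sum_{k<N}\psi_j\circ\hat f^k\le N(h_j+2\eta),\qquad
\sum_{k<N}I_{j-1}\circ\hat f^k\ge N(h_{j-1}-\eta),\qquad
\sigma_j(x|N)\ge2^{-N(\chi_j+\eta)}.
\]
Then $\hat\mu(G)\to1$ as $m\to\infty$. Only countably many such sets occur, so a single set $\Omega$ serves for all the almost sure statements below. Let $\mu^\omega\asymp\mu$ be the conditional measure of $\hat\mu$ given $\omega\in\Omega$.

\medskip\noindent\textbf{Step 1: Good scales.}
Let $n=n(t,x)$ be the first integer with $\sigma_j(x|n)\le2^{-t-a_j}$. Then $\sigma_j(x|n)\asymp2^{-t-a_j}$ and $n\lesssim t+a_j$, and each value of $n$ occurs for boundedly many $t$. Put $G_t=\{x:\hat f^{n(t,x)}(\omega,x)\in G\}$. By Birkhoff's theorem and Fatou's lemma,
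\begin{equation}\label{eq:goodscales}
\uAv\mu(\Lambda\setminus G_t)\lesssim1-\hat\mu(G).
\end{equation}

\medskip\noindent\textbf{Step 2: Pieces of leaves.}
Since $n(t,\cdot)$ is a stopping time, the atoms of $\hat f^{-n(t,x)}\xi_{j-1}$ at the points $(\omega,x)$ form a partition of $\Lambda$. Let $S$ be one of these atoms and $\mu_S$ the conditional measure of $\mu^\omega$ on it. By Lemma~\ref{lem:straight}, $S$ has diameter $\lesssim2^{-t-a_j}$, so it meets $O(1)$ cubes $Q\in\cD_t$. By the same lemma and the continuity of $E_j$,
\[
\dist\bigl(x-y,E_j(\omega,x_Q)\bigr)=o(2^{-t})\qquad\text{for }x,y\in S\cap Q.
\]
Let $t$ be large in terms of $a$ and $m$. It follows that $S$ meets $O_K(1)$ atoms of $\cP_t(a)$, and that $S\cap P$ has diameter $O_K(2^{-t-a_j-m})$ for each $P\in\cP_t(a+m\one_j)$.

\medskip\noindent\textbf{Step 3: The mass of one box.}
Put $Y=S\cap P\cap G_t$. Suppose that $x,y\in Y$ share their first $k$ letters, where $n\le k<n+N$. Then $\sigma_j(x|k)\gtrsim\sigma_j(x|(n+N))\gtrsim2^{-t-a_j-N(\chi_j+\eta)}$. By \eqref{eq:secant1}, the left side of \eqref{eq:close} is $O_{K,\eta}(2^{-m+N(\chi_j+\eta)})$, which is at most $\delta$ for large $m$. By Lemma~\ref{lem:count}, $Y$ meets at most $2^{N(h_j+3\eta)}$ cylinders of length $n+N$. For almost every $x\in G_t$, the second condition defining $G$ says that $\mu_S[x|(n+N)]\le2^{-N(h_{j-1}-\eta)}$. Hence, for almost every $S$,
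\[
\mu_S(P\cap G_t)\le2^{-N(\gamma_j\chi_j-4\eta)}\le2^{-(\gamma_j-\eps/2)m}.
\]

\medskip\noindent\textbf{Step 4: Conclusion.}
Call $P\in\cP_t(a+m\one_j)$ \emph{heavy} if it lies in the set in the statement. An atom of $\cP_t(a)$ contains at most $2^{(\gamma_j-\eps)m}$ heavy atoms. By Steps 2 and 3, the part of $G_t$ covered by heavy atoms has $\mu_S$-measure $O_K(2^{-\eps m/2})$. Integrate over $S$, use $\mu\lesssim\mu^\omega$, and add \eqref{eq:goodscales}. The total is at most $\eps$ for large $m$.
\end{proof}

\begin{cor}\label{cor:box}
We have $\gamma_j\le1$ for all $j$. Fix $K$. For shapes $a\le b$ with entries at most $R$, both $\lAv$ and $\uAv$ of $H_\mu(\cP_t(b)\mid\cP_t(a))$ equal
\[
\sum_j\gamma_j(b_j-a_j)+o(R)\qquad(R\to\infty),
\]
uniformly in $a$, $b$, $\omega\in\Omega$ and the $K$-frame.
\end{cor}

\begin{proof}
Proposition~\ref{prop:box} gives $\lAv H_\mu(\cP_t(a+m\one_j)\mid\cP_t(a))\ge(1-\eps)(\gamma_j-\eps)m$ for $m\ge m_0$. This entropy is at most $m$, so $\gamma_j\le1$. Changing one coordinate at a time gives the lower bound in the statement.

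Put $c=(R,\dots,R)$. Then $H_\mu(\cP_t(c)\mid\cP_t(0))\le H_\mu(\cD_{t+R}\mid\cD_t)+O_K(1)$, and $\sum_{t\le T}H_\mu(\cD_{t+R}\mid\cD_t)\le R\,H_\mu(\cD_{T+R})$. By Proposition~\ref{prop:dim}(1),
\[
\uAv H_\mu(\cP_t(c)\mid\cP_t(0))\le\gamma R+O_K(1).
\]
Subtracting the lower bounds for the pairs $0\le a$ and $b\le c$ gives the upper bound.
\end{proof}

\section{Sum set estimate}\label{sec:sum}

A \emph{level-$i$ component} of a probability measure $\eta$ on $\R$ is its conditional measure on an interval of $\cD_i$, chosen at random according to $\eta$. We use Hochman's inverse theorem.

\begin{thm}[{\cite[Theorem~2.7]{Hoc}}]\label{thm:hochman}
For every $\eps>0$ and every large integer $m$ there is $\delta>0$ such that the following holds for all large $N$. Let $\eta,\zeta$ be probability measures on $[0,1)$. Let $I$ be the set of $i\in\{1,\dots,N\}$ such that, with probability greater than $1-\eps$, a level-$i$ component of $\eta$ has $\cD_{i+m}$-entropy greater than $(1-\eps)m$. Let $J$ be the set of $i\in\{1,\dots,N\}$ such that, with probability greater than $1-\eps$, a level-$i$ component of $\zeta$ has $\cD_{i+m}$-entropy less than $\eps m$. If $H_{\eta*\zeta}(\cD_N)<H_\eta(\cD_N)+\delta N$, then $|I\cup J|>(1-\eps)N$.
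\end{thm}

We need a version for variables that are only nearly independent. It plays the role that Wu's sum set theorem \cite{Wu} has in \cite{LPTX,LPZ}. For a real random variable $Y$ write $Y_k=\lfloor2^kY\rfloor$.

\begin{lem}\label{lem:sum}
Let $\beta\in[0,1]$ and $\beta'>0$. Suppose that, for each $L$ in a sequence tending to infinity, we have random variables $Y,Z\in[0,1)$ and a finite partition $\cG$ of the sample space, with the following properties.
\begin{enumerate}[(a)]
\item Up to errors $o(L)$,
\begin{gather*}
H(Y_L\mid\cG)\le\beta L,\qquad H(Z_L\mid\cG)\le\beta'L,\qquad H(Y_L,Z_L\mid\cG)\ge(\beta+\beta')L,\\
H((Y+Z)_L\mid\cG)\le\beta L.
\end{gather*}
\item For every $\eps>0$, every large $m$, every $L$ large in terms of $\eps$ and $m$, and all $0\le k,l\le L$, the conditional information of $Z_{l+m}$ given $(\cG,Y_k,Z_l)$ is at least $\beta'm/2$ with probability at least $1-\eps$.
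\end{enumerate}
Then $\beta=1$.
\end{lem}

\begin{proof}
Fix a small $\eps<\beta'/4$, then a large $m$, then $\delta$ from Theorem~\ref{thm:hochman}, and then a large $N$. Below, $o(1)$ refers to $L\to\infty$. Choose $k$ uniformly among the multiples of $N$ in $[0,L-N]$. Let $\nu$ be the conditional law of the pair of fractional parts $(\{2^kY\},\{2^kZ\})$ given $(\cG,Y_k,Z_k)$. Let $\eta,\zeta$ be its marginals and $\nu^+$ its image under addition. These are random measures.

We use the chain rule, (a), and the fact that conditioning reduces entropy. Since $(Y_k,Z_k)$ determines $(Y+Z)_k$ up to two choices, we get, up to errors $o(1)$,
\[
\E H_\eta(\cD_N)\le\beta N,\quad\E H_\zeta(\cD_N)\le\beta'N,\quad\E H_\nu(\cD_N)\ge(\beta+\beta')N,\quad\E H_{\nu^+}(\cD_N)\le\beta N+1.
\]
So $\E H_\eta(\cD_N)\to\beta N$, and the mutual information $H_\eta(\cD_N)+H_\zeta(\cD_N)-H_\nu(\cD_N)$ tends to $0$ in mean. By Pinsker's inequality, the total variation distance between $\nu$ and $\eta\times\zeta$ on the fixed partition $\cD_N$ tends to $0$ in probability. Rounding both coordinates to scale $2^{-N}$ changes the $\cD_N$-entropy of their sum by $O(1)$. Therefore
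\[
\E\bigl[H_{\eta*\zeta}(\cD_N)-H_\eta(\cD_N)\bigr]\le C
\]
for large $L$, with an absolute constant $C$. By concavity of entropy, the quantity in brackets is always at least $-C$. If $N\ge2C/(\eps\delta)$, Markov's inequality and Theorem~\ref{thm:hochman} give $|I\cup J|>(1-\eps)N$ with probability at least $1-\eps$.

A level-$i$ component of $\zeta$ is the law of $\{2^kZ\}$ given $(\cG,Y_k,Z_{k+i})$. If its $\cD_{i+m}$-entropy is less than $\eps m$, then the information in (b), with $l=k+i$, is less than $\beta'm/2$ with conditional probability at least $1/2$. By (b), such components have total probability at most $2\eps$. Hence $(1-\eps)\E|J|\le2\eps N$, and $\E|I|\ge(1-O(\eps))N$. Finally,
\[
H_\eta(\cD_N)\ge\frac1m\sum_{i=1}^NH_\eta(\cD_{i+m}\mid\cD_i)-m\ge(1-\eps)^2|I|-m .
\]
Taking expectations gives $\beta\ge1-O(\eps)-m/N$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Projection and growth of dimension}\label{sec:growth}

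We return to the setting of Section~\ref{sec:boxes}.

\begin{thm}\label{thm:fill}
Suppose that \eqref{eq:nonint} holds for the index $j$. If $\gamma_{j+1}>0$, then $\gamma_j=1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:C}, assuming Theorem~\ref{thm:fill}]
The vector $(\gamma_1,\dots,\gamma_d)$ has the form $(1,\dots,1,c,0,\dots,0)$ with $c\in[0,1]$. So \eqref{eq:LY} reads $S_\mu(\gamma)=h$, that is, $\gamma=\dL\mu$. By Proposition~\ref{prop:dim}(2) with $g=f$, the lower pointwise dimension of $\mu$ is at least $\gamma$ almost everywhere. The upper pointwise dimension is at most $\dL\mu$ by Section~\ref{sec:pressure}. This proves the first assertion.

The splitting is H\"older continuous, so $S_\mu(s_0)$ is the integral against $\hat\mu$ of a fixed H\"older function on $\Sigma^-\times\Lambda$. By \cite{Bow75}, exactly one ergodic measure has $\dL\mu=s_0$, and it is quasi-Bernoulli. Its dimension is $s_0$, and every other ergodic measure has $\dH\mu\le\dL\mu<s_0$. Together with \eqref{eq:upper}, this proves the second assertion.
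\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Let $e_k(\omega,x)$ be a unit vector in $E_k(\omega,x)$, and let $e_i^*(\omega,x)$ be the dual basis. Put
\[
c_{ik}(\omega,\omega',x)=e_i^*(\omega',x)\bigl(e_k(\omega,x)\bigr),\qquad\text{so that}\qquad
e_i^*(\omega',x)=\sum_kc_{ik}\,e_k^*(\omega,x).
\]
The matrix $(c_{ik})$ and its inverse are uniformly bounded. It is upper triangular, because the flag $W(x)$ does not depend on the past. By \eqref{eq:distortion},
\begin{equation}\label{eq:transition}
|c_{ik}(\omega w,\omega'w,x)|\asymp\frac{\sigma_k(w)}{\sigma_i(w)}\,|c_{ik}(\omega,\omega',\varphi_wx)| .
\end{equation}

\medskip\noindent\textbf{Step 1: Selection of the pasts.}
Condition \eqref{eq:nonint} says that $c_{j,j+1}(\omega^0,\omega^1,x^0)\neq0$ for some $\omega^0,\omega^1,x^0$. This is an open condition. The measure $\mu_-$ has full support, and its image under $\omega\mapsto\omega w$ is absolutely continuous. So we may assume that $\omega^0w,\omega^1w\in\Omega$ for every word $w$. For large $n$ put
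\[
w=x^0|n,\qquad\omega=\omega^0w,\qquad\omega'=\omega^1w,\qquad R=\Bigl\lfloor\log\frac{\sigma_j(w)}{\sigma_{j+1}(w)}\Bigr\rfloor=O(n).
\]
Let $a$ be the shape with $a_i=R$ for $i\le j$ and $a_i=0$ for $i>j$. Consider the rescaled matrix $\tilde c_{ik}(x)=2^{a_i-a_k}c_{ik}(\omega,\omega',x)$. We claim that, uniformly in $x\in\Lambda$ and $n$,
\begin{equation}\label{eq:shear}
|\tilde c_{ii}|\asymp1,\qquad|\tilde c_{j,j+1}|\asymp1,\qquad\tilde c_{ik}=O(\theta^n)\ \text{ for all other }(i,k).
\end{equation}
The second estimate follows from \eqref{eq:transition}, since $\varphi_wx$ is close to $x^0$. If $i<k\le j$ or $j<i<k$, then $|\tilde c_{ik}|\lesssim\sigma_k(w)/\sigma_i(w)$. If $i\le j<k$, then
\[
|\tilde c_{ik}|\lesssim\frac{\sigma_j(w)}{\sigma_i(w)}\cdot\frac{\sigma_k(w)}{\sigma_{j+1}(w)} .
\]
So the third estimate follows from (L1).

\medskip\noindent\textbf{Step 2: The two systems of boxes.}
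For $\omega'$ use the frame $\ell'_{Q,i}=e_i^*(\omega',x_Q)$. For $\omega$ use $\ell_{Q,i}=\tilde c_{ji}(x_Q)\,e_i^*(\omega,x_Q)$ if $i\in\{j,j+1\}$, and $\ell_{Q,i}=e_i^*(\omega,x_Q)$ otherwise. These are $K$-frames, with $K$ independent of $n$. Let $\cP'_t$ and $\cP_t$ be their partitions. For $x\in Q\in\cD_t$ put $y_i=2^{t+a_i}\ell_{Q,i}(x)$ and $y'_i=2^{t+a_i}\ell'_{Q,i}(x)$.

By \eqref{eq:shear}, on each cube $y'$ is a linear function of $y$ with bounded coefficients. So each atom of $\cP_t(a)$ meets $O(1)$ atoms of $\cP'_t(a)$. Let $Y=\{y_j\}$ and $Z=\{y_{j+1}\}$ be the fractional parts. On an atom of $\cP_t(a)$ every $y_i$ varies by less than $1$, so \eqref{eq:shear} gives
\begin{equation}\label{eq:sum}
y'_j=Y+Z+\text{constant}+O(\theta^n)\qquad\text{on each atom of }\cP_t(a).
\end{equation}

\medskip\noindent\textbf{Step 3: Dimension growth.}
Put $L=\lfloor n\log(1/\theta)\rfloor$, so that $R=O(L)$. Choose $x$ according to $\mu$ and, independently, $t$ uniformly in $\{1,\dots,T\}$. Let $\cG$ record $t$ and $\cP_t(a)(x)$. Then $(\cG,Y_k,Z_l)$ records $t$ and $\cP_t(a+k\one_j+l\one_{j+1})(x)$. Only finitely many averages over $t$, with $k,l,m\le L$, are used below. Take $T$ so large that each lies within $1/L$ of the interval between its lower and upper limits.

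We check the hypotheses of Lemma~\ref{lem:sum} with $\beta=\gamma_j$ and $\beta'=\gamma_{j+1}$. Corollary~\ref{cor:box} for $\omega$ gives the first three estimates in (a). By \eqref{eq:sum} and Corollary~\ref{cor:box} for $\omega'$,
\[
H((Y+Z)_L\mid\cG)\le\frac1T\sum_{t\le T}H_\mu\bigl(\cP'_t(a+L\one_j)\mid\cP'_t(a)\bigr)+O(1)\le\gamma_jL+o(L).
\]
Proposition~\ref{prop:box}, for $\omega$ and the index $j+1$, gives (b), since its threshold $m_0$ depends neither on the past nor on the shape. Letting $n\to\infty$, we conclude that $\gamma_j=1$.
\end{proof}

\section{Approximation by Bernoulli horseshoes}\label{sec:approx}

\subsection{Construction of the horseshoes}
Let $(\Lambda,f)$ be a transitive $C^{1+\alpha}$ repeller, and let $\mu$ be an ergodic measure of entropy $h>0$. Put $S=S_\mu$ and $J=\{j:\chi_j<\chi_{j+1}\}$. The next statement is Katok's construction (see \cite[Supplement]{KH} and \cite[Section~5]{CPZ}). We include the proof because we need this particular form.

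\begin{prop}\label{prop:katok}
For every $\eps>0$ there are a closed coordinate ball $B$, centered on $\Lambda$ and of radius less than $r_0/2$, and, for infinitely many $n$, a family $\cW_n$ of at least $2^{n(h-\eps)}$ branches of length $n$ that map $B$ into its interior, with the following properties. For all $\varphi\in\cW_n$, $z\in B$ and $1\le j\le d$:
\begin{enumerate}[(i)]
\item $D\varphi(z)$ maps $\cC_k\setminus\{0\}$ into the interior of $\cC_k$ for all $k\in J$;
\item if $F$ is a flag with $F_k\subset\cC_k$ for all $k\in J$, then $D\varphi(z)$ multiplies the volume on $F_j$ by at least $2^{-n(S(j)+\eps)}$;
\item a product of $l$ consecutive one-step factors of $\wedge^jD\varphi(z)$ has norm at most $2^{-lS(j)+\eps n}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta>0$ be small in terms of $\eps$, $\alpha\log\kappa$, and the nonzero differences of exponents. The Oseledets--Pesin reduction theorem \cite[Theorem~S.2.10]{KH} gives measurable linear isomorphisms $C(\hat x)\colon T_{x}M\to\R^d$, for almost every pre-history $\hat x$, with $\|C(\hat f^{-k}\hat x)^{\pm1}\|\le K(\hat x)2^{\eta k}$ for $k\ge0$. In these coordinates $(Df)^{-1}$ is block diagonal, and the block of an exponent $\chi$ has singular values in $[2^{-\chi-\eta},2^{-\chi+\eta}]$.

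Put $\cC_k(b)=\{|v_{>k}|\le b|v_{\le k}|\}$. By compactness there are $b_0\in(0,1/2)$ and $\delta>0$ such that every matrix $A$ within $\delta$ of such a block diagonal matrix has three properties:
\begin{itemize}
\item $A\,\cC_k(b)\subset\cC_k(\theta b)$ for $k\in J$ and $b_0\le b\le2$;
\item if $F_k\subset\cC_k(b_0)$ for all $k\in J$, then $A$ multiplies the volume on $F_j$ by at least $2^{-S(j)-(d+1)\eta}$;
\item $\|\wedge^jA\|\le2^{-S(j)+(d+1)\eta}$.
\end{itemize}

Take a set $\Gamma$ of positive measure on which $K\le K_0$. Follow the branches of $\hat x\in\Gamma$ from a point within $2\rho$ of $x$. In the above coordinates, the derivative at step $k$ differs from the block diagonal one by $O(K_0^22^{2\eta k}(\kappa^{-k}\rho)^\alpha)$. This is less than $\delta$ for all $k$ if $\rho$ is small. By the Brin--Katok theorem \cite{BK}, we may decrease $\rho$ and shrink $\Gamma$ so that the Bowen balls of radius $4\rho$ and large order $n$, around base points of $\Gamma$, have measure at most $2^{-n(h-\eps/2)}$. Shrink $\Gamma$ again so that its base points lie within $\rho/10$ of a point $x_*\in\Lambda$, and so that $C$ is nearly constant on $\Gamma$. Let $B=\overline B(x_*,\rho)$, with coordinates given by one of these values of $C$.

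For infinitely many $n$ we have $\hat\mu(\Gamma\cap\hat f^n\Gamma)\ge\hat\mu(\Gamma)^2/2$. Let $\cW_n$ consist of the branches of length $n$ along the pre-histories in $\Gamma\cap\hat f^n\Gamma$. For large $n$ they map $B$ into its interior. Their images cover a set of measure at least $\hat\mu(\Gamma)^2/2$, and each image lies in one of the Bowen balls above. This gives the cardinality bound. The changes of coordinates at the two ends are close to the identity, and $\cC_k(2)$ enters $\cC_k(b_0)$ after boundedly many steps. So the three properties give (i)--(iii), the changes of norm in (iii) costing at most $(K_02^{\eta n})^{2d}$.
\end{proof}

The fixed point of a branch in $\cW_n$ is a periodic point $q\in\Lambda$. By (i), every $k\in J$ is a gap of $q$, and $W_k(q)\setminus\{0\}$ lies in the interior of $\cC_k$.

\begin{prop}\label{prop:approx}
Let $q$ be such a point. Suppose that $p$ is pinching, twisting and linked to $q$, and that consecutive Lyapunov exponents of $p$ differ by at least $\beta\in(0,1]$. Assume that $\eps<\min\{h,\beta\}$. Then some iterate of $f$ has a totally dominated, $su$-non-integrable horseshoe repeller in $\Lambda$, carrying a fully supported Bernoulli measure $\nu$ with
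\[
\dL\nu\ge\dL\mu-C\eps/\beta .
\]
The constant $C$ depends only on $f$ and $\alpha$.
\end{prop}

\begin{proof}
Use coordinates near $p$ in which $D=D\varphi_p(p)$ is diagonal, with entries of decreasing modulus. Let $B_p$ be a small closed ball around $p$ on which $D\varphi_p$ satisfies the cone condition, and on which the $j$-planes in $\cC_j$ are uniformly transverse to $V^j_p$. In \eqref{eq:asymp} for $p$ we may take $\theta=2^{-c\beta n_p}$, where $c=\frac12\min\{1,\alpha\log\kappa\}$.

\medskip\noindent\textbf{Step 1: Connections.}
Compose the branch linking $p$ to $q$ with a high power of $\varphi_q$. We get a branch $u$ such that $z=u(p)$ lies in the interior of $B$, and the flag $F=Du(p)W(p)$ satisfies $F_k\subset\cC_k$ for $k\in J$. So Proposition~\ref{prop:katok}(ii) applies to $F$.

By Lemma~\ref{lem:steer} and compactness, finitely many branches on $B$ suffice to take every flag over $B\cap\Lambda$ into a fixed small neighborhood of $(p,W(p))$. Passing to a fixed proportion of $\cW_n$, we may assume that one of them, $u'$, does this for all the flags $(\varphi(z),D\varphi(z)F)$, $\varphi\in\cW_n$. Put
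\[
m=\Bigl\lceil\frac{4\eps n}{\alpha c\beta n_p}\Bigr\rceil,\qquad
\tilde\varphi=\varphi_p^m\circ u'\circ\varphi\circ u\circ\varphi_p^m\qquad(\varphi\in\cW_n).
\]
For large $n$ these are distinct branches, of a common length $n'=n(1+O(\eps/\beta))$, and they map $B_p$ into its interior.

\medskip\noindent\textbf{Step 2: The cone condition.}
Put $A(y)=2^{nS(j)}\wedge^jD\varphi(y)$ and $\bw'=\wedge^jDu(p)\bw_j$. By (ii), (iii) and a telescoping sum over the one-step factors, for $y\in B$,
\[
|A(z)\bw'|\gtrsim2^{-\eps n},\qquad\|A(y)\|\lesssim2^{\eps n},\qquad\|A(y)-A(z)\|\lesssim2^{2\eps n}|y-z|^\alpha .
\]
Let $x\in B_p$, and let $\bw$ be a unit $j$-vector representing a plane in $\cC_j$. The point $y=u(\varphi_p^mx)$ is within $O(\theta^m)$ of $z$. By \eqref{eq:asymp},
\[
\wedge^jD(u\circ\varphi_p^m)(x)\,\bw=b\,\lambda_j^m\bigl(\bw'+O(\theta^{\alpha m})\bigr),\qquad|b|\asymp1 .
\]
Applying $A(y)$ to the bracket gives $A(z)\bw'$ with relative error $O(2^{3\eps n}\theta^{\alpha m})=O(2^{-\eps n})$. So after $u'$ the plane is still uniformly transverse to $V^j_p$. The last factor $\varphi_p^m$ brings it within $O(\theta^m)$ of $W_j(p)$.

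Every vector of $\cC_j$ lies in a $j$-plane contained in $\cC_j$. Hence, for large $n$, $D\tilde\varphi$ satisfies the cone condition on $B_p$. Moreover, it multiplies the volume on each $j$-plane in $\cC_j$, $1\le j\le d$, by
\begin{equation}\label{eq:volume}
\gtrsim|\lambda_j|^{2m}2^{-n(S(j)+\eps)}=2^{-n(S(j)+O(\eps/\beta))}.
\end{equation}
Fix a large $n$.

\medskip\noindent\textbf{Step 3: Non-integrability.}
Let $v$ be the twisting loop. Since $Dv(p)W_j(p)$ is transverse to $V^j_p(v(p))$, the branch $\tilde v=\varphi_p^l\circ v\circ\varphi_p^l$ maps $B_p$ into its interior and satisfies the cone condition there, for a fixed large $l$. Let $N$ be a large multiple of $n'n_p$. Consider the following branches of length $N$:
\begin{itemize}
\item all compositions of $N/n'$ of the maps $\tilde\varphi$;
\item the branch $\varphi_p^{N/n_p}$;
\item the branch $v_*=\tilde v^{\,n_p-1}\circ\varphi_p^k\circ\tilde v$, where $k$ is chosen to make the length $N$.
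\end{itemize}
They generate a horseshoe repeller $\Lambda'\subset\Lambda\cap B_p$ for $f^N$. It contains $p$ and is totally dominated.

For the constant pre-history of $p$, the lines $E_i$ are the eigenlines of $D$. Take also a pre-history $\hat p'$ whose first backward step is $v_*$, and put $V'=E_{j+1}(\hat p')\oplus\dots\oplus E_d(\hat p')$. Then $D(\varphi_p^k\circ\tilde v)(p)V'\subset\cC^j$. By \eqref{eq:asymp}, as $k\to\infty$ the space $V'$ tends to
\[
D\tilde v(p)^{-1}V^j_p(\tilde v(p))=D^{-l}\,Dv(p)^{-1}V^j_p(v(p)).
\]
This space is transverse to all sums of $j$ eigenlines. So for large $N$ the line $E_{j+1}(\hat p')\subset V'$ does not lie in the sum of $W_{j-1}(p)$ and the $(j+1)$-th eigenline. This is \eqref{eq:nonint}, for every $j$.

\medskip\noindent\textbf{Step 4: The measure.}
Give equal weights to the compositions of the $\tilde\varphi$, and weight zero to the two other branches. Per iterate of $f$, this Bernoulli measure has entropy at least $h-O(\eps/\beta)$. By \eqref{eq:volume}, the sum of its $j$ smallest exponents is at most $S(j)+O(\eps/\beta)$ for every $j$. All exponents are at least $\log\kappa$, so its Lyapunov dimension is at least $\dL\mu-O(\eps/\beta)$. By total domination the exponents depend continuously on the weights. We can therefore make all the weights positive.
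\end{proof}

\subsection{Proofs of Theorems~\ref{thm:B} and~\ref{thm:A}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By \eqref{eq:upper} and the upper semicontinuity of $s_0$, only lower bounds are needed, and we may assume that $s_0>0$. Let $0<s<s_0$ and choose an ergodic $\mu$ with $\dL\mu>s$. The point $p$ is fixed, so Proposition~\ref{prop:approx} with small $\eps$ gives a horseshoe $(\Lambda',f^N)$ and a Bernoulli measure $\nu$ with $\dL\nu>s$. By Theorem~\ref{thm:C}, $\dH\nu>s$. The measure $\frac1N\sum_{i<N}f^i_*\nu$ is $f$-ergodic and also has dimension greater than $s$. This proves the equalities.

If $g$ is $C^1$-close to $f$, then the continuation of $\Lambda'$ for $g^N$ lies in $\Lambda_g$, since its $g$-orbit stays near $\Lambda_f$. The partial dimensions of $\nu$ sum to $\dL\nu$, so Proposition~\ref{prop:dim}(2) gives $\dH\Lambda_g>s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
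Each of $\dH\Lambda_g$, $\overline{\dim}_{\mathrm B}\Lambda_g$ and $s_0(g)$ is the maximum of its values on the transitive components, and all three vanish on a finite component. So we may assume that $\Lambda_f$ is transitive and infinite. For $r>1$ the theorem follows from Theorem~\ref{thm:B} and Proposition~\ref{prop:open}.

Let $r=1$. The $C^2$ maps are dense in $U_f$. By Proposition~\ref{prop:open}, so are the $C^2$ maps that satisfy the hypotheses of Theorem~\ref{thm:B}. At such a map, $g\mapsto s_0(g)-\dH\Lambda_g$ vanishes and is upper semicontinuous. Hence the set $\{g:s_0(g)-\dH\Lambda_g<1/k\}$ has dense interior for every $k\ge1$. Let $\cV$ be the intersection of these interiors and apply \eqref{eq:upper}.
\end{proof}

\section{Proofs of the results on surfaces and on non-linear IFSs}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Choose an ergodic $\mu$ with $\dL\mu>\dH\Lambda$, and apply Proposition~\ref{prop:katok} with small $\eps$. Suppose first that $\chi_1=\chi_2$. By (ii), the branches in $\cW_n$ multiply the length of every vector by at least $2^{-n(\chi_1+\eps)}$. Their images are disjoint, so they generate a subset of $\Lambda$ of dimension at least $(h-\eps)/(\chi_1+\eps)$. Since $\dL\mu=h/\chi_1$, this is impossible for small $\eps$.

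So $\chi_1<\chi_2$. By (ii) and (iii), the exponents of the point $q$ of Proposition~\ref{prop:approx} are within $O(\eps)$ of $\chi_1$ and $\chi_2$. Thus $q$ is pinching, with $\beta$ independent of $\eps$, and it is linked to itself. If $q$ were twisting, Proposition~\ref{prop:approx} with $p=q$ and Theorem~\ref{thm:C} would contradict the choice of $\mu$. So $q$ is not twisting.

For $x\in\Lambda$, let $\cL(x)$ be the set of lines $Du(x)^{-1}V^1_q(u(x))$, where $u$ ranges over the branches at $x$ with $u(x)\in B(q,r_0)$. It is nonempty, and $D_xf\,\cL(x)\subset\cL(fx)$. Each of its lines extends continuously to nearby points of $\Lambda$. So if $\#\cL(x)\ge k$, the same holds near $x$. It then holds everywhere, because every point has a preimage near $x$. As $q$ is not twisting, $\cL(q)$ consists of eigenlines. Hence $\#\cL$ is constant and equal to $1$ or $2$, and $\cL$ is continuous and invariant.

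If there is a dominated splitting, then $\cL(x)$ consists of the strong directions of a dense set of pre-histories of $x$. The weak eigenline at $q$ is not such a direction. So $\#\cL=1$, and the strong direction depends only on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
The SSC is an open condition, and the maps $\phi_i^{-1}$ define an expanding map near the attractor. All our arguments involve only a neighborhood of the repeller. Each perturbation in Appendix~\ref{app} changes the derivative at one point and is supported near that point. It can equally be made by adding a small smooth bump to one $\phi_i$. The open conditions used there persist under perturbations that are $C^1$-small and bounded in $C^{1+\alpha}$, so they are open in $C^r(U,\R^d)^m$ for $r>1$. The proof of Theorem~\ref{thm:A} therefore applies.
\end{proof}

\appendix
\section{Open and dense property of the hypotheses}\label{app}

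\begin{prop}\label{prop:open}
Let $1<r\le\infty$, let $(\Lambda_f,f)$ be an infinite transitive $C^r$ repeller, and let $U_f$ be a small $C^r$-open neighborhood of $f$. Every nonempty open set $\cU\subset U_f$ has a nonempty open subset on which the hypotheses of Theorem~\ref{thm:B} hold.
\end{prop}

We use the same letters for periodic points and branches and for their continuations. For a loop $v$ at $p$, and for $i$ a gap of $p$ or $i=d$, put
\[
V^i(v)=Dv(p)^{-1}V^i_p(v(p)),\qquad\tau_i(v)=\Theta^i_p(v(p))\bigl(\wedge^iDv(p)\,\bw_i\bigr),\qquad\tau_0(v)=1 .
\]
Thus $\tau_i(v)\neq0$ exactly when $V^i(v)$ is transverse to $W_i(p)$, and $\tau_d(v)\neq0$ always. By \eqref{eq:asymp}, for two loops $v,v'$,
\begin{equation}\label{eq:compose}
\lambda_i^{-n}\,\tau_i(v'\circ\varphi_p^n\circ v)\longrightarrow\tau_i(v')\,\tau_i(v).
\end{equation}
Let $p_n$ be the fixed point of $\varphi_p^n\circ v$, and $A_n$ the derivative there. Then $p_n\to p$. By \eqref{eq:asymp}, $\lambda_i^{-n}\wedge^iA_n$ tends to a rank one operator with image $\R\bw_i$ and trace $\tau_i(v)$. Hence:
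\begin{itemize}
\item[$(*)$] If $\tau_i(v)\ne0$ and $n$ is large, then $i$ is a gap of $p_n$ (or $i=d$), and the product of the first $i$ eigenvalues of $A_n$ has the sign of $\lambda_i^n\tau_i(v)$.
\end{itemize}

Call a loop \emph{non-trivial} if $v(p)$ is not on the orbit of $p$. Such loops exist, because $\Lambda$ is infinite and preimages are dense. The \emph{trajectory} of $v$ is the pre-history of $p$ that follows $v$ and then $\varphi_p$ forever. If $v$ is non-trivial, then $v(p)$ is not periodic, so it occurs once in the trajectory and is isolated in its closure. Add to the map a small linear term that vanishes at $v(p)$, multiplied by a bump function supported near $v(p)$. This $C^r$-small perturbation replaces $Dv(p)$ by any prescribed nearby matrix. It changes neither the trajectory nor $D\varphi_p(p)$, nor the derivatives $D\varphi_p^n(v(p))$.

\subsection*{Pinching and twisting}
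The removal of non-real eigenvalues in the next proof follows an idea of \cite{BV}.

\begin{lem}\label{lem:pt}
There is a nonempty open subset of $\cU$ on which some periodic point $p$ is pinching and twisting.
\end{lem}

\begin{proof}
Both properties are open, so it suffices to find one such map. Take a map in $\cU$ and a periodic point $p$ with the largest possible number of gaps. Perturb the derivative at $p$ so that the eigenvalues have distinct moduli, apart from conjugate pairs whose arguments are irrational multiples of $\pi$.

Suppose that such a pair occupies the positions $j,j+1$. Then Lemma~\ref{lem:asymp} applies, with $R$ an irrational rotation of a plane $\Pi$. Take a non-trivial loop $v$ with $v(p)$ close to $p$, and put $T=L(v(p))\wedge^jDv(p)|_\Pi$. Consider the conditions that $\tau_i(v)=0$ for a gap $i$, and that $T$ is a multiple of an isometry. Each defines a proper algebraic subset of the possible matrices $Dv(p)$. For the last one, this holds because $L(v(p))$ is close to the projection onto $\Pi$. After a perturbation, none of the conditions holds.

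By the singular value decomposition, there is a rotation $R_*$ such that the eigenvalues of $R_*T$ have distinct moduli. Along a sequence with $R^n\to R_*$, the operators $\rho^{-n}\wedge^jA_n$ tend to an operator with the same nonzero eigenvalues as $R_*T$. So $j$ is a gap of $p_n$ for some large $n$. By $(*)$, so are all the gaps of $p$. This contradicts maximality, and hence $p$ is pinching.

For a non-trivial loop $v$, twisting requires that finitely many nonzero polynomials in $Dv(p)$ do not vanish. One more perturbation achieves this.
\end{proof}

Replace $\cU$ by this subset. For $1\le j<d$, let $\cE_j$ be the set of maps in $\cU$ that have a periodic point $q'$ with the following properties: the $j$-th and $(j+1)$-th eigenvalues of $D\varphi_{q'}(q')$ are not real, every other index is a gap of $q'$, and $p$ is linked to $q'$. The set $\cE_j$ is open.

\subsection*{Tangencies create rotations}

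\begin{lem}\label{lem:tangency}
Let $g\in\cU$, let $q$ be a periodic point off the orbit of $p$, and let $k$ be a gap of $q$. Let $u$ be a branch at $p$ with $z=u(p)\in B(q,r_0)$. Suppose that $F_j=Du(p)W_j(p)$ satisfies
\[
F_j\cap V^k_q(z)\neq0\qquad\text{and}\qquad F_j+V^k_q(z)\neq T_zM .
\]
Then $g$ lies in the closure of $\cE_j$.
\end{lem}

\begin{proof}
\textbf{Step 1: A loop that is tangent only at the index $j$.}
Composing $u$ with a power of $\varphi_q$, we may assume that $z$ is off the orbit of $p$. By Lemma~\ref{lem:steer}, some branch $u'$ at $q$ sends $W_k(q)$ to a plane transverse to $V^k_p$. Put $v_n=u'\circ\varphi_q^n\circ u$. By \eqref{eq:asymp} at $q$, we have $V^k(v_n)\to Du(p)^{-1}V^k_q(z)$. Pass to a subsequence along which $V^i(v_n)$ has a limit $V^i$ for every $i$. If $k\ge j$, then $V^j\supset V^k$ meets $W_j(p)$ non-trivially. If $k\le j$, then $V^j\subset V^k$, so $V^j$ and $W_j(p)$ do not span. In both cases $V^j$ is not transverse to $W_j(p)$.

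Describe $(V^i)$ by an invertible matrix whose first $i$ rows annihilate $V^i$, in the eigenbasis at $p$. Transversality at the index $i$ means that the $i$-th leading principal minor is nonzero. The matrices whose $j$-th leading minor vanishes form a polynomial image of a real vector space, since a singular $j\times j$ block factors through $\R^{j-1}$. No other leading minor vanishes identically on this set, as the matrix of the transposition $(j,j+1)$ shows. So $(V^i)$ is a limit of chains that fail to be transverse at the index $j$ only. For large $n$, we can move $(V^i(v_n))$ to such a chain by an arbitrarily small change of $Du(p)$.

This change can be made in a neighborhood of $z$ that does not depend on $n$. Indeed, the trajectory of $v_n$ first follows a fixed pre-history of $p$, which passes through $z$ once and accumulates only on the orbit of $q$. The rest of it converges uniformly to a pre-history of $q$ that accumulates only on the orbit of $p$, and $z$ is not a preimage of $q$. Thus an arbitrarily small perturbation of $g$ has a non-trivial loop $v$ with
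\[
\tau_j(v)=0,\qquad\tau_i(v)\neq0\quad(i\neq j).
\]

\medskip\noindent\textbf{Step 2: Unfolding.}
If $\tau_{j-1}(v)\tau_{j+1}(v)<0$, we first prepare a second loop $v'=v\circ\varphi_p^m\circ v\circ\varphi_p^m\circ v$, with $m$ large and even. As in \eqref{eq:compose}, $\tau_i(v')$ has the sign of $\tau_i(v)$ for $i\ne j$. The point $v'(p)$ is close to $v(p)$ and different from it, so it is outside the closure of the trajectory of $v$. A small perturbation near $v'(p)$ gives $\tau_j(v')\ne0$ without affecting $v$.

Now take a small one-parameter family of maps that replaces $Dv(p)$ by $Dv(p)R_s$, $|s|\le s_1$. Here $R_s$ is the rotation by $s$ in the plane of the $j$-th and $(j+1)$-th eigenvectors at $p$, and it fixes the other eigenvectors. For $i\neq j$ the number $\tau_i(v)$ does not change, while $\tau_j(v)=c\sin s$.

We have $c\ne0$. Otherwise, at $s=0$, the linear form $e\mapsto\Theta^j_p(v(p))(\wedge^jDv(p)(\bw_{j-1}\wedge e))$ would vanish on $W_{j+1}(p)$. It also vanishes on the complement $V^{j+1}(v)\subset V^j(v)$, so it would be zero. But it is nonzero, since $W_{j-1}(p)\cap V^j(v)=0$.

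If $\tau_{j-1}(v)\tau_{j+1}(v)<0$, take $s_1$ so small that no $\tau_i(v')$ vanishes in the family. Then replace $v$ by $v'\circ\varphi_p^l\circ v$, with $l$ large and even, and use \eqref{eq:compose}. In either case we now have a loop $v$ such that $\tau_i(v)\neq0$ for $i\neq j$ and $\tau_{j-1}(v)\tau_{j+1}(v)>0$ throughout the family, while $\tau_j(v)$ has opposite signs at $s=\pm s_1$.

\medskip\noindent\textbf{Step 3: Non-real eigenvalues.}
Let $n$ be large and even. Statement $(*)$ holds uniformly in $s$ for $i\ne j$. So the $j$-th and $(j+1)$-th eigenvalues of $A_n$ are separated in modulus from the others, their product is positive, and their sum is real and continuous in $s$. At $s=\pm s_1$ both are real and have the sign of $\tau_j(v)/\tau_{j-1}(v)$. Their sum therefore vanishes for some $s$, and then they are purely imaginary.

It remains to link $p$ to $p_n$. Put $\varphi=\varphi_p^n\circ v$ and let $i\neq j$. On a small ball around $p$, which $\varphi$ maps into itself, $\lambda_i^{-n}\wedge^iD\varphi$ is uniformly close to a rank one operator with image $\R\bw_i$ and nonzero trace. So it maps a small projective neighborhood of $\bw_i$ into itself as a uniform contraction. It follows that $D\varphi^l(p)W_i(p)\to W_i(p_n)$ as $l\to\infty$. For large $l$ the branch $\varphi^l$ links $p$ to $p_n$, and the map with parameter $s$ lies in $\cE_j$.
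\end{proof}

\subsection*{Rotations remove tangencies}

\begin{proof}[Proof of Proposition~\ref{prop:open}]
For $j=1,\dots,d-1$ in turn, replace $\cU$ by $\cU\cap\cE_j$ if this set is nonempty. The resulting open set $\cU$ is, for each $j$, either contained in $\cE_j$ or disjoint from it. Let $g\in\cU$ and let $q$ be a periodic point. We show that $p$ is linked to $q$. This is clear if $q$ is on the orbit of $p$, so assume that it is not.

Let $\cS$ be the set of pairs $(u(p),Du(p)W(p))$, where $u$ is a branch at $p$. Its closure $\overline\cS$ in the flag bundle is invariant under all branches. On the part of $\overline\cS$ over $B(q,r_0)$ consider
\[
\Xi(z,F)=\sum_{i=1}^d\ \sum_{k\text{ gap of }q}\dim\bigl(F_i\cap V^k_q(z)\bigr).
\]
Each term is upper semicontinuous. So the minimum of $\Xi$ is attained at some $(z,F)\in\cS$, and each term is constant on a neighborhood $\mathcal N$ of $(z,F)$ in $\overline\cS$. Write $V^k=V^k_q(z)$ and
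\[
J_i=\{k\text{ gap of }q:\ F_i\cap V^k\ne F_{i-1}\cap V^k\},\qquad1\le i\le d.
\]
Since $V^k$ decreases with $k$, each $J_i$ is an initial segment of the set of gaps. Each gap $k$ belongs to exactly $d-k$ of the sets $J_i$. If $J_1\subset\dots\subset J_d$, these are the last $d-k$ sets. Then $F_k\cap V^k=0$ for every gap $k$, and $p$ is linked to $q$.

Otherwise $J_{j+1}\subsetneq J_j$ for some $j$, and we derive a contradiction. For $k\in J_j\setminus J_{j+1}$ we have $F_j\cap V^k\neq0$ and $F_j+V^k\ne F_{j+1}+V^k$. By Lemma~\ref{lem:tangency}, $\cU$ meets $\cE_j$. Hence $g\in\cE_j$.

Let $F'$ be any flag at $z$ that differs from $F$ exactly in its $j$-th member. If $k$ lies in both $J_j$ and $J_{j+1}$, or in neither, then $\dim(F'_j\cap V^k)=\dim(F_j\cap V^k)$. If $k\in J_j\setminus J_{j+1}$, then $F_{j+1}\cap V^k\subset F_j$, so $F'_j\cap V^k=F_{j-1}\cap V^k$ has smaller dimension than $F_j\cap V^k$. Thus $\Xi(z,F')<\Xi(z,F)$. The same reasoning applies at every point of $\mathcal N$. By minimality, no flag in $\overline\cS$ differs exactly in its $j$-th member from a flag in $\mathcal N$ over the same point.

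But let $q'$ be the periodic point given by $g\in\cE_j$. Since $p$ is linked to $q'$, the set $\overline\cS$ contains a pair $(q',F^0)$ with $F^0_i=W_i(q')$ for all $i\neq j$. It also contains $(q',F^1)$, where $F^1=D\varphi_{q'}(q')F^0$. The eigenvalues on $W_{j+1}(q')/W_{j-1}(q')$ are not real, so $F^0$ and $F^1$ differ exactly in their $j$-th members. By Lemma~\ref{lem:steer}, and because $(z,F)\in\cS$, some branch sends $(q',F^0)$ into $\mathcal N$. The image of $(q',F^1)$ under the same branch gives the contradiction.
\end{proof}

\end{document}
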